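\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}
\usepackage{parskip}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator{\Hessian}{Hess}
\DeclareMathOperator{\support}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dbar}{\bar\partial}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Global irregularity of the $\bar\partial$-Neumann problem without analytic discs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in $\C^n$, $n\geq3$, condition R can fail on a smooth bounded pseudoconvex domain whose boundary contains no analytic disc. We also show that the failure can be forced by the germ of such a boundary at one point.
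\end{abstract}

\section{Introduction}

On a bounded pseudoconvex domain $\Omega\subset\C^n$, H\"ormander's theorem \cite{Ho65} solves the equation $\dbar u=f$ in $L^2$ and produces the $\dbar$-Neumann operators $N_q$. When the boundary is smooth, one asks whether $N_q$ preserves smoothness up to the boundary. This property is called global regularity. The same property of the Bergman projection $P=I-\dbar^*N_1\dbar$ is called condition R. It follows from global regularity of $N_1$.

The positive results begin with Kohn's work on strongly pseudoconvex domains \cite{Ko63}. The work of D'Angelo \cite{DA82} and Catlin \cite{Ca87} extended them to domains of finite type. Beyond finite type, Boas--Straube proved global regularity for domains with a plurisubharmonic defining function \cite{BS91}. They also proved it when the points of infinite type form a complex manifold on which a certain cohomology class vanishes \cite{BS93}.

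The negative results come from the worm domains of Diederich--Forn\ae ss \cite{DF77a}. Following Kiselman \cite{Ki91}, Barrett \cite{Ba92} showed that Sobolev estimates fail on these domains. Christ \cite{Ch96} then showed that condition R fails; see also Siu \cite{Si01}. Versions of Barrett's theorem in higher dimension are in \cite{BaS12} and \cite{KPS24}.

Each of these domains has a complex manifold in its boundary, and the obstruction is the class of \cite{BS93} on that manifold. The obstruction is also global: for a fixed Sobolev level there is no local obstruction, by Barrett \cite{Ba86} and Chen \cite{Ch91}. See \cite[Section 3]{BS99} for both points. For compactness of $N_1$ the situation is known to be different. Matheos \cite{Ma97} found a domain with no analytic disc in the boundary and with $N_1$ not compact, but his domain is globally regular. For recent work on discs and compactness, see \cite{WYZ26}.

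Another approach uses the Diederich--Forn\ae ss index \cite{DF77b}. This is the supremum of the $\eta\in(0,1)$ for which $-(-\rho)^\eta$ is plurisubharmonic for some defining function $\rho$. Berndtsson--Charpentier \cite{BC00} proved that $P$ is bounded on $W^s$ when $2s$ is less than the index. Liu \cite{Li19} proved that index one implies global regularity under two additional hypotheses, and Liu--Straube \cite{LS22} removed one of them. The index is defined without reference to varieties in the boundary. It is therefore natural to ask whether such varieties are needed for irregularity, that is, whether a boundary without them always satisfies condition R.

In this paper we show that the answer is no. By an analytic disc we mean a nonconstant holomorphic map from the unit disc. As far as we know, the following is the first failure of condition R on a smooth pseudoconvex domain with no analytic disc in the boundary.

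\begin{theorem}\label{mainthm}
Let $n\geq3$ and $\epsilon>0$. There is a bounded pseudoconvex domain $\Omega\subset\C^n$ with smooth boundary such that
\begin{enumerate}
\item $\partial\Omega$ contains no analytic disc;
\item for some $f\in C^\infty(\overline\Omega)$, the function $Pf$ belongs neither to $W^\epsilon(\Omega)$ nor to $L^{2+\epsilon}(\Omega)$.
\end{enumerate}
\end{theorem}

The formula for $P$ and the theorem of Berndtsson--Charpentier give the following.

\begin{corollary}
For $n\geq 3$ there are smooth bounded pseudoconvex domains in $\C^n$, with no analytic disc in the boundary and with arbitrarily small Diederich--Forn\ae ss index, on which $N_1$ is not globally regular.
\end{corollary}

Our second theorem shows that condition R, unlike an estimate at a fixed Sobolev level, has local obstructions. These too need no analytic disc.

\begin{theorem}\label{2ndthm}
Let $n\geq3$. There are a bounded pseudoconvex domain $\Omega\subset\C^n$ with smooth boundary and a point $p\in\partial\Omega$ such that
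\begin{enumerate}
\item $\partial\Omega$ contains no analytic disc;
\item condition R fails on every smooth bounded pseudoconvex domain that coincides with $\Omega$ in some neighborhood of $p$.
\end{enumerate}
Moreover, $\Omega$ can be taken arbitrarily close in the $C^\infty$ topology to a fixed smooth convex domain.
\end{theorem}

Our construction needs a third variable, and we have not been able to prove either theorem in $\C^2$.

The idea is to replace the annulus of the worm by a tower of branched covers with dense branch points. The limit of the tower contains no disc; this is a variant of Wermer's construction \cite{We82}. Each stage covers a worm with the same winding. The trace that appears in Bell's transformation formula \cite{Be82} therefore reduces every stage to a problem in one variable with the same critical exponent. For that problem we follow Christ's plan of playing an a priori estimate against the scaling limit of Kiselman and Barrett. We do not use Christ's theorem itself. Our a priori estimate is elementary and local, and it is this locality that lets us pass to the limit.

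Section \ref{preliminary} introduces the models. Sections \ref{onevariable}--\ref{removing} prove their irregularity and remove the discs. The two theorems are proved in Sections \ref{proof1} and \ref{proof2}.

\section{Preliminary}\label{preliminary}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for $L^2$ norms and inner products, and $A^2(W)$ for the holomorphic functions in $L^2(W)$. The complex Hessian is denoted by $\Hessian$. The models use coordinates
\[
(z,y,w)\in\C^*\times\C^{n-2}\times\C,\qquad x=\log|z|.
\]
Fix a smooth function $\chi$ on $\R$ with $\chi=0$ on $(-\infty,0]$, $\chi''>0$ on $(0,\infty)$ and $\chi(1)=1$.

Let $\{a_k\}_{k\geq1}$ be dense in the annulus $|x|<1$. Put $Q_0=y_1$, $r_0=1/4$, and for $k\geq1$,
\[
\eta_k=\frac{r_{k-1}^2}{30},\qquad r_k=\min\Big\{\frac{\eta_k}{k},\,k^{-2^k}\Big\},\qquad Q_k=Q_{k-1}^2-\eta_k(z-a_k).
\]
The polynomial $Q_k(z,y_1)$ is monic in $y_1$ of degree $2^k$. Define
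\[
\pi_k(z,y,w)=(z,Q_k(z,y_1),y_2,\dots,y_{n-2},w),\qquad v_r(y)=\sum_j\chi(|y_j|^2-r^2),
\]
and $u_k=v_{r_k}\circ\pi_k$. The functions $u_k$ are smooth, nonnegative and plurisubharmonic.

If $|x|\leq2$ and $|Q_k|\leq2r_k$, then $|Q_{k-1}|^2\leq2r_k+11\eta_k<r_{k-1}^2$. Also $2r_k<r_{k-1}$. By induction,
\begin{equation}\label{nested}
|x|\leq2\ \text{ and }\ |Q_k|,|y_2|,\dots,|y_{n-2}|\leq2r_k\quad\Longrightarrow\quad u_l=0\ \text{ for all } l<k.
\end{equation}

A model depends on numbers $\beta,\gamma,a>0$ and an integer $N\geq2$ with
\begin{equation}\label{parameters}
36\gamma^2+\beta^2<2\gamma(N-1),
\end{equation}
and on positive numbers $\epsilon_0=1,\epsilon_1,\epsilon_2,\dots$. We always take the $\epsilon_l$ so small that $\sum\epsilon_lu_l$ converges in $C^\infty$ on compact sets. For $0\leq k\leq\infty$, let
\[
U_k=\chi(x^2-1)+\sum_{l\leq k}\epsilon_lu_l,\qquad \Psi_k=e^{\gamma x^2}(aU_k)^N,\qquad \rho_k=|w-e^{i\beta x}|^2-1+\Psi_k.
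\]
Fix $0<c<1/2$ so small that $\{\Psi_0\leq2c\}\subset\{|x|<2,\ \max_j|y_j|<1/2\}$, and put
\[
W_k=\{|w|<c,\ \rho_k<0\}.
\]
These sets decrease with $k$. Since $\rho_k=|w|^2-2\Re(we^{-i\beta x})+\Psi_k$, on $W_k$ we have
\begin{equation}\label{small}
0\leq\Psi_k<2|w|,\qquad 0<-\rho_k<2|w|.
\end{equation}

The next lemma is the usual computation for worm domains.

\begin{lemma}\label{levi}
Let $u(z,y)\geq0$ be smooth and plurisubharmonic on an open subset of $\{|x|<3\}$, and let $\rho=|w-e^{i\beta x}|^2-1+e^{\gamma x^2}u^N$. Then $\{\rho<0\}$ is pseudoconvex at the points where $\rho=0$ and $d\rho\neq0$. On an analytic disc in $\{\rho=0\}$ the following hold.
\begin{enumerate}
\item If $z$ is constant, then so is $w$.
\item Wherever $u>0$, both $dz$ and $\Hessian_u$ vanish on the tangent vector of the disc.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a local branch of $\log z$. Put $q=e^{-i\beta(\log z)/2}$ and $\lambda=\gamma x^2+\beta\arg z$. Then
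\[
|q|^2\rho=|wq|^2-2\Re(wq^2)+e^\lambda u^N.
\]
We have $N(N-1)|A|^2+2Nu\Re(A\overline B)\geq-\frac{N}{N-1}u^2|B|^2$ for complex numbers $A,B$. Hence
\[
\Hessian_{e^\lambda u^N}\geq e^\lambda u^N\Big(\Hessian_\lambda-\frac{|\partial\lambda|^2}{N-1}\Big)+Ne^\lambda u^{N-1}\Hessian_u .
\]
The expression in parentheses equals $\frac14\big(2\gamma-\frac{4\gamma^2x^2+\beta^2}{N-1}\big)|dz/z|^2$, and its coefficient is positive by (\ref{parameters}). So $|q|^2\rho$ is plurisubharmonic, which gives pseudoconvexity. On a disc in $\{\rho=0\}$, both $|wq|^2$ and $e^\lambda u^N$ must be harmonic. The first fact says that $wq$ is constant and gives (1). The second gives (2).
\end{proof}

We now isolate the local properties of the Bergman projection that will be used.

\begin{definition}
Let $W$ be a bounded open subset of $\{|w|<c\}$. An \emph{approximate projection} on $W$ with constant $M$ is a linear map $T:L^2(W)\to A^2(W)$ of norm at most one such that
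\begin{equation}\label{approx}
|\langle f-Tf,g\rangle|\leq M\|f\|\,\|\dbar g\|.
\end{equation}
Here $f\in L^2(W)$, and $g$ is any function with $g,\dbar g\in L^2(W)$ that vanishes on $\{|w|>c'\}$ for some $c'<c$.
\end{definition}

\begin{lemma}\label{local}
Let $\Omega$ be a bounded pseudoconvex domain, and let $\Omega'$ be open and closed in $\Omega\cap\{|w|<c\}$. Let $\Pi$ be a biholomorphic change of the first $n-1$ variables, defined near $\overline{\Omega'}$, that maps $\Omega'$ onto $W$. Identify $L^2(W)$ with $L^2(\Omega')$ by the unitary map $g\mapsto(\det\Pi')\,g\circ\Pi$. Then $Tf=(Pf)|_{\Omega'}$ is an approximate projection on $W$.
\end{lemma}

\begin{proof}
Extend $f$ and $g$ by zero to $\Omega$. The extension of $g$ is in the domain of $\dbar$. H\"ormander's theorem gives $\|g-Pg\|\leq C\|\dbar g\|$, and $\langle f-Pf,g\rangle=\langle f,g-Pg\rangle$. The change of variables alters $\|\dbar g\|$ by a bounded factor.
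\end{proof}

Finally, for a positive noninteger $s$ and a holomorphic function $h$ on an open set $W\subset\{0<|w|<c\}$, we put
\[
|h|_s=\big\||w|^{-s}h\big\|\quad\text{if }s<1,\qquad |h|_s=\sup_W\Big|\frac{\partial^mh}{\partial w^m}\Big|\quad\text{if }s>1,\ m=\lfloor s\rfloor.
\]

\section{A problem in one variable}\label{onevariable}

Write $\zeta=t+i\theta$, and put $\Theta=\beta+\pi/2$ and $S=\{|\theta|<\Theta\}$. Let $\omega_0(\theta)$ be a positive constant times the length of $\{x\in[-1,1]:|\theta+\beta x|<\pi/2\}$. Fubini's theorem gives
\[
\widehat\omega(\nu):=\int e^{-2i\nu\theta}\omega_0(\theta)\,d\theta=C\,\frac{\sin(\pi\nu)\sin(2\beta\nu)}{\nu^2},\qquad C>0.
\]
All zeros of $\widehat\omega$ are real. We call $s>0$ \emph{admissible} if $\widehat\omega(s)\neq0$ and $\cos(2s\Theta)\neq0$. This excludes only a discrete set, which contains the positive integers.

In this section $D$ is an open subset of $\{t>t_0\}$ on which $\theta$ is bounded. The weight $\omega$ is bounded, measurable and positive on $D$, and zero off $D$. We assume that, as $t\to\infty$,
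\begin{itemize}
\item[(i)] $\omega(t+i\theta)\to\omega_0(\theta)$ for each $|\theta|<\Theta$;
\item[(ii)] $\liminf\ \inf_{|\theta|\leq\Theta'}\omega(t+i\theta)>0$ for each $\Theta'<\Theta$;
\item[(iii)] $\sup\{|\theta|:t+i\theta\in D\}\to\Theta$.
\end{itemize}
Norms and inner products on $D$ are taken with respect to $\omega\,dA$. Let $\mathcal H$ be the space of holomorphic functions in $L^2(D,\omega)$. Let $\|G\|_*$ be the norm of the restriction of $G$ to $\{t<t_0+2\}$. A pair $(H,F)\in\mathcal H\times L^2(D,\omega)$ has \emph{defect at most $M$} if
\[
|\langle H-F,G\rangle|\leq M\|G\|_*\qquad\text{for all }G\in\mathcal H.
\]
We also use the norm
\[
[H]_s^2=\sup_{\tau}\int_{\tau<t<\tau+1}|H|^2e^{2st}\omega\,dA.
\]

\begin{lemma}\label{limits}
Let $\tau_j\to\infty$, and let $g_j$ be holomorphic on $D$ with $[g_j]_0$ bounded. After passing to a subsequence, $g_j(\cdot+\tau_j)$ converges locally uniformly on $S$ to a function $g_\infty$ that is bounded on every narrower strip. Moreover,
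\[
\int_Dg_j(\zeta)k(\zeta-\tau_j)\,\omega\,dA\longrightarrow\int_Sg_\infty k\,\omega_0\,dA
\]
for every continuous $k$ that is $O((1+|t|)^{-2})$ on horizontal strips.
\end{lemma}

\begin{proof}
The first statement follows from (ii), the mean value inequality and Montel's theorem. By Fatou's lemma, $\int|g_\infty|^2\omega_0\,dA$ is uniformly bounded over the strips $\tau<t<\tau+1$. For the second statement, the region $|t-\tau_j|>L$ contributes $O(1/L)$. By (iii) and the Cauchy--Schwarz inequality, the region $|t-\tau_j|\leq L$, $|\theta|>\Theta'$ contributes $O\big((\Theta-\Theta'+o(1))^{1/2}\big)$. On the remaining region we use (i) and dominated convergence.
\end{proof}

The next lemma is the a priori estimate. It requires no rate of convergence in (i).

\begin{lemma}\label{apriori}
Let $s$ be admissible. If $(H,F)$ has defect at most $M$ and $\|e^{st}H\|<\infty$, then
\[
[H]_s\leq C\big(\|e^{st}F\|+\|H\|+M\big),
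\]
where $C$ does not depend on $H$, $F$ or $M$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $H_j,F_j,M_j$ as in the statement with $[H_j]_s=1$ and $\|e^{st}F_j\|+\|H_j\|+M_j\to0$. Put $g_j=e^{s\zeta}H_j\in\mathcal H$. For $g\in\mathcal H$, use the test function $G=e^{s\zeta-\delta\zeta^2}g$ and let $\delta\to0$. We obtain
\begin{equation}\label{null}
\Big|\int_Dg_j\,\overline g\,e^{-2is\theta}\omega\,dA\Big|\leq\delta_j\|g\|,
\end{equation}
where $\delta_j\to0$ does not depend on $g$.

Choose $\tau_j$ with $\int_{\tau_j<t<\tau_j+1}|g_j|^2\omega\,dA\geq1/2$. Since $\|H_j\|\to0$, we have $\tau_j\to\infty$. Let $g_\infty$ be given by Lemma \ref{limits}.

We first show that $g_\infty=0$. Let $g(\zeta)=\int e^{i\xi\zeta}\varphi(\xi)\,d\xi$ with $\varphi\in C_0^\infty(\R)$. Applying (\ref{null}) to $g(\cdot-\tau_j)$ gives $\int_Sg_\infty\overline g\,e^{-2is\theta}\omega_0\,dA=0$. By Cauchy's theorem,
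\[
\int_\R g_\infty(t+i\theta)\overline{g(t+i\theta)}\,dt=\int_\R g_\infty(t)\overline{g(t+2i\theta)}\,dt .
\]
Integrating in $\theta$, we find
\[
\int_\R g_\infty(t)\int_\R e^{-i\xi t}\,\overline{\varphi(\xi)}\,\widehat\omega(s-i\xi)\,d\xi\,dt=0.
\]
The function $\widehat\omega(s-i\xi)$ has no zero for real $\xi$. So the Fourier transform of the bounded function $g_\infty|_\R$ vanishes, and $g_\infty=0$.

Next fix a small $\epsilon>0$, and consider the measures
\[
d\mu_j=\frac{|g_j|^2\,\omega\,dA}{\cosh(\epsilon(t-\tau_j))}.
\]
Their masses $|\mu_j|$ lie between $1/4$ and $C/\epsilon$. The mass of $\{|t-\tau_j|>L\}$ tends to zero as $L\to\infty$, uniformly in $j$. Since $g_\infty=0$, property (iii) shows that $\mu_j\{\,|\,|\theta|-\Theta|>d\}\to0$ for every $d>0$.

Now take $g=g_j/\cosh(\epsilon(\zeta-\tau_j))$ in (\ref{null}). These functions are bounded in $\mathcal H$. On $D$ we have $\cosh(\epsilon(\zeta-\tau_j))=(1+O(\epsilon))\cosh(\epsilon(t-\tau_j))$. Hence the real part of the integral in (\ref{null}) is
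\[
\big(\cos(2s\Theta)+O(\epsilon)+o(1)\big)|\mu_j|.
\]
For small $\epsilon$ this does not tend to zero, which contradicts (\ref{null}).
\end{proof}

The last lemma of this section is Barrett's scaling argument in our setting.

\begin{lemma}\label{scaling}
Let $s>\pi/(2\beta)$ be admissible and $m=\lfloor s\rfloor$. There is no constant $C$ with the following property: for every $F\in C_0^\infty(D)$ there is an $H\in\mathcal H$ such that $\|H\|\leq C\|F\|$, the pair $(H,F)$ has defect at most $C\|F\|$, and
\begin{equation}\label{expansion}
H=\sum_{j=1}^mc_je^{-j\zeta}+H',\qquad c_j\in\C,
\end{equation}
with $[H']_s\leq C\|e^{st}F\|$.
\end{lemma}

\begin{proof}
Suppose there is such a constant. Put $\nu_0=\pi/(2\beta)$, and choose $F\in C_0^\infty(S)$ with $\int_SFe^{\nu_0\bar\zeta}\omega_0\,dA\neq0$. For large $\tau$, let $H_\tau$ correspond to $F(\cdot-\tau)$. Then $\|H_\tau\|\lesssim1$ and $[H_\tau']_s\lesssim e^{s\tau}$.

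On a fixed disc in $S$, both $H_\tau(\cdot+\tau)$ and $H'_\tau(\cdot+\tau)$ are bounded. Hence the numbers $c_je^{-j\tau}$ are bounded. Along a sequence $\tau\to\infty$, the functions $H_\tau(\cdot+\tau)$ converge to a function $H_\infty\in L^2(S,\omega_0)$ as in Lemma \ref{limits}, and
\[
H_\infty=\sum_{j=1}^mb_je^{-j\zeta}+H'_\infty,\qquad\int_{\sigma<t<\sigma+1}|H'_\infty|^2\omega_0\,dA\lesssim e^{-2s\sigma}\quad(\sigma\in\R).
\]

Let $G=e^{\nu\zeta-\delta\zeta^2}$ with $0<\nu<\min\{1,s\}$ and $\delta>0$. Then $\|G(\cdot-\tau)\|_*\to0$. The bound on the defect and Lemma \ref{limits} give $\int_S(H_\infty-F)\overline G\,\omega_0\,dA=0$. We may let $\delta\to0$ by dominated convergence. Since $e^{\nu\bar\zeta}=e^{\nu\zeta}e^{-2i\nu\theta}$, Cauchy's theorem yields
\begin{equation}\label{mellin}
\widehat\omega(\nu)\int_\R H_\infty(t)e^{\nu t}\,dt=\int_SFe^{\nu\bar\zeta}\omega_0\,dA .
\end{equation}

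On the real axis, $H_\infty$ is bounded and $H'_\infty=O(e^{-st})$. So the integral on the left of (\ref{mellin}) extends meromorphically to $0<\Re\nu<s$, with at most simple poles at the integers. The function $\widehat\omega$ vanishes at $\nu_0$, and it vanishes to second order if $\nu_0$ is an integer. Thus the left side vanishes at $\nu_0$. The right side is entire and does not vanish there, a contradiction.
\end{proof}

\section{Branched covers of a worm}\label{covers}

In this section we treat one finite stage of the construction. The point is that the exponent $s$ below does not depend on the stage.

\begin{proposition}\label{stage}
Let $k<\infty$, and let $s>\pi/(2\beta)$ be admissible. There is no approximate projection $T$ on $W_k$ such that $|Tf|_s<\infty$ for all $f\in C_0^\infty(W_k)$.
\end{proposition}

\begin{proof}
Suppose that $T$ is one, and put $m=\lfloor s\rfloor$. We will contradict Lemma \ref{scaling}. Constants in this proof may depend on $k$.

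\emph{Step 1. The covering.} Let
\[
\Psi^\flat=e^{\gamma x^2}a^N\big(\chi(x^2-1)+\epsilon_kv_{r_k}(y)\big)^N .
\]
Choose $0<c_k\leq c$ so small that $\Psi^\flat\leq2c_k$ implies $|x|\leq2$ and $\max_j|y_j|\leq2r_k$. We have $\Psi_k\geq\Psi^\flat\circ\pi_k$. By (\ref{nested}), equality holds where $\Psi^\flat\circ\pi_k\leq2c_k$. Therefore, by (\ref{small}),
\[
W:=W_k\cap\{|w|<c_k\}=\pi_k^{-1}(W^\flat),
\]
where $W^\flat=\{|w|<c_k,\ |w-e^{i\beta x}|^2+\Psi^\flat<1\}$. The map $\pi_k:W\to W^\flat$ is proper of degree $d=2^k$, with Jacobian $J=\partial Q_k/\partial y_1$. From now on we apply $T$ to functions on $W$, extended by zero, and restrict the result to $W$.

On $W^\flat$ we have $\Re(we^{-i\beta x})>0$. So there is a unique holomorphic function $\zeta=t+i\theta$ on $W^\flat$ with $w=e^{-\zeta}$ and $|\theta+\beta x|<\pi/2$. For $t>t_0:=-\log c_k$, the fiber of $W^\flat$ over $\zeta$ is
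\[
W^\flat_\zeta=\big\{(z,y):|\theta+\beta x|<\pi/2,\ \ e^{-t}+e^t\Psi^\flat<2\cos(\theta+\beta x)\big\}.
\]
Let $D$ be the set of $\zeta$ with nonempty fiber, and put $\omega(\zeta)=\int_{W^\flat_\zeta}|z|^{-2}\,dV$.

For fixed $t$ and $y=0$, the two inequalities define a convex set of pairs $(\theta,x)$ that contains $(0,0)$. Also $\Psi^\flat$ is nondecreasing in each $|y_j|$. Hence every fiber is a connected Reinhardt domain, and every vertical section of $D$ is an interval containing $\theta=0$.

All fibers lie in the compact set $\{\Psi^\flat\leq 2c_k\}$, and $W^\flat_\zeta\subset\{\Psi^\flat<2e^{-t}\}$. The zero set of $\Psi^\flat$ is $\{|x|\leq1,\ \max_j|y_j|\leq r_k\}$. It follows that $D$ and $\omega$ satisfy the assumptions of Section \ref{onevariable}.

\emph{Step 2. The reduction to one variable.} The formula
\[
\iota G=d^{-1/2}J\cdot\Big(\frac{G(\zeta)}{zw}\Big)\circ\pi_k
\]
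defines an isometry $\iota:L^2(D,\omega)\to L^2(W)$ with $\iota\mathcal H\subset A^2(W)$. Let $E=\iota^*$. Then $E\iota=I$, and $E$ commutes with multiplication by functions of $\zeta$. In particular $\|e^{st}Eh\|\leq\||w|^{-s}h\|$.

For $h\in A^2(W)$, let $h^\flat$ be the sum of $h/J$ over the preimages under $\pi_k$. This function is square integrable and holomorphic off the branch locus, so it is holomorphic on $W^\flat$. Monomials are orthogonal on each fiber. Therefore
\begin{equation}\label{trace}
Eh(\zeta)=\frac{w}{\sqrt d\,\omega(\zeta)}\int_{W^\flat_\zeta}h^\flat\,\bar z^{-1}\,dV=\frac{w}{2\pi i\sqrt d}\oint h^\flat(z,0,w)\,dz,
\end{equation}
where the contour is any circle $|z|=\text{const}$ in the fiber. So $Eh\in\mathcal H$.

For $f\in L^2(W)$ put $H_f=ETf$; then $\|H_f\|\leq\|f\|$. Let $\kappa(t)$ be a cutoff function that vanishes for $t\leq t_0+1$ and equals one for $t\geq t_0+2$. For $G\in\mathcal H$, both $\|(1-\kappa)\iota G\|$ and $\|\dbar(\kappa\,\iota G)\|$ are at most $C\|G\|_*$. Applying (\ref{approx}) to $g=\kappa\,\iota G$, we see that
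\begin{equation}\label{defect}
(H_f,Ef)\ \text{ has defect at most }C\|f\|.
\end{equation}

\emph{Step 3. The expansion.} Let $f\in C_0^\infty(W)$. We claim that $H_f$ has the form (\ref{expansion}) with $\|e^{st}H'\|<\infty$. If $s<1$, the sum is empty and the claim follows from $|Tf|_s<\infty$.

Let $s>1$ and $h=Tf$. The function $\Psi^\flat$ does not depend on $y_1$ for $|y_1|\leq r_k$, so the mean value property gives
\[
h^\flat(z,0,w)=\frac1{\pi r_k^2}\int_{|Q_k(z,y_1)|<r_k}h(z,y_1,0,\dots,0,w)\,\overline J\,dA(y_1).
\]
By (\ref{trace}), the $m$th derivative of $H_f/w$ with respect to $w$ is bounded on $D$. Integrate it from $w=0$ along the positive real axis, and then along the arcs $|w|=\text{const}$, which are the vertical sections of $D$. This shows that $H_f/w$ is a polynomial in $w$ of degree less than $m$, plus $O(|w|^m)$. Since $m+1>s$, the claim follows.

We also need functions $F_1,\dots,F_m$ with $\|e^{st}F_j\|<\infty$ such that each pair $(e^{-j\zeta},F_j)$ has finite defect. They come from Bell's construction \cite{Be81}. The function
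\[
g=\kappa\,\iota(e^{-j\zeta})=d^{-1/2}\kappa Jw^{j-1}/z
\]
is smooth near $\overline W$, and $\partial\rho_k/\partial w\neq0$ there. So we can successively choose smooth functions $b_1,\dots,b_{m+1}$, vanishing near $|w|=c_k$, such that
\[
g':=g-\frac{\partial}{\partial w}\sum_{l=1}^{m+1}b_l\rho_k^l=O(|\rho_k|^{m+1}).
\]
The sum vanishes on $\partial W$, so $g-g'$ is orthogonal to $A^2(W)$. Put $F_j=Eg'$. By (\ref{small}) we have $\|e^{st}F_j\|<\infty$. Finally, $\langle e^{-j\zeta}-F_j,G\rangle=\langle(1-\kappa)e^{-j\zeta},G\rangle$ for $G\in\mathcal H$, so the defect is finite.

\emph{Step 4. The estimate.} Let $f\in C_0^\infty(W)$, and write $|\mathbf c|=\sum|c_j|$ for the coefficients in the expansion of $H_f$. The pair $(H',Ef-\sum c_jF_j)$ has defect at most $C(\|f\|+|\mathbf c|)$. Lemma \ref{apriori} gives
\[
[H']_s\leq C\big(\||w|^{-s}f\|+|\mathbf c|\big).
\]
If $m\geq1$, compare the two sides of (\ref{expansion}) on the unit disc centered at a large real number $\tau$. This gives $\sum|c_j|e^{-j\tau}\leq C(\|f\|+e^{-s\tau}[H']_s)$, with $C$ independent of $\tau$. Hence
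\[
|\mathbf c|\leq Ce^{m\tau}\|f\|+Ce^{(m-s)\tau}[H']_s .
\]
Fixing $\tau$ large, we can absorb the last term. We conclude that
\begin{equation}\label{final}
|\mathbf c|+[H']_s\leq C\big\||w|^{-s}f\big\|.
\end{equation}

The space $C_0^\infty(W)$ is dense in $L^2(W,|w|^{-2s})$, and $f\mapsto H_f$ is continuous in $L^2$. So the expansion and (\ref{final}) hold for every $f$ with $|w|^{-s}f\in L^2(W)$. Take $f=\iota F$ with $F\in C_0^\infty(D)$. Then (\ref{defect}) and (\ref{final}) contradict Lemma \ref{scaling}.
\end{proof}

\section{Removing the analytic discs}\label{removing}

We now pass to $k=\infty$. The discs disappear for every choice of the $\epsilon_k$, and the irregularity survives when the $\epsilon_k$ decrease fast enough.

\begin{lemma}\label{nodisc}
The set $\{\rho_\infty=0,\ |x|\leq2\}$ contains no analytic disc.
\end{lemma}

\begin{proof}
Consider a holomorphic map from a disc into this set.

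Suppose first that $z$ is not constant. By Lemma \ref{levi}, $U_\infty$ vanishes wherever $dz\neq0$, and hence on the whole disc. Thus $|x|\leq1$ and $|Q_k|\leq r_k$ for all $k$. After shrinking the disc, we may write $y_1$ as a holomorphic function of $z$ on a disc $|z-z_0|<2d$ contained in $\{|x|<1\}$. Choose $k>1/d$ with $|a_k-z_0|<d$. On the circle $|z-a_k|=d$ we have $|Q_k|\leq r_k<\eta_kd$. By Rouch\'e's theorem, the function
\[
Q_{k-1}^2=\eta_k(z-a_k)+Q_k
\]
has exactly one zero inside this circle, counted with multiplicity. This is impossible for a square.

So $z$ is constant, and by Lemma \ref{levi} so is $w$. Then $U_\infty$ is constant on the disc. It is a sum of subharmonic functions with positive coefficients, so each summand is harmonic. If $g$ is holomorphic and $\chi(|g|^2-r^2)$ is harmonic, then either $g$ is constant or $|g|\leq r$. Since $r_k\to0$, the coordinates $y_2,\dots,y_{n-2}$ are constant.

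If $y_1$ were not constant, its image would contain a closed disc of some radius $d>0$, on which $|Q_k(z,\cdot)|\leq r_k$ for all $k$. Since $Q_k$ is monic of degree $2^k$, Cauchy's inequality gives $d^{2^k}\leq r_k\leq k^{-2^k}$. This fails for large $k$. Hence the map is constant.
\end{proof}

\begin{proposition}\label{limit}
Fix $\beta,\gamma,a,N,c$ and an admissible $s>\pi/(2\beta)$. Given positive numbers $\bar\epsilon_k$, one can choose $0<\epsilon_k\leq\bar\epsilon_k$ for $k\geq1$ so that the following holds. No approximate projection $T$ on $W_\infty$ satisfies an estimate
\begin{equation}\label{loss}
|Tf|_s\leq M\|f\|_{C^M},\qquad f\in C_0^\infty(W_\infty),
\end{equation}
for any integer $M$.
\end{proposition}

\begin{proof}
Call an open set $W'$ \emph{$M$-regular} if it carries an approximate projection with constant $M$ that satisfies (\ref{loss}) for all $f\in C_0^\infty(W')$.

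Suppose that $\epsilon_1,\dots,\epsilon_k$ have been chosen. We claim that there is a compact set $L_k\subset W_k$ such that no open set $W'$ with $L_k\subset W'\subset W_k$ is $k$-regular.

Otherwise there are $k$-regular sets $W^\nu\subset W_k$ that eventually contain each compact subset of $W_k$. Let $T^\nu$ be the corresponding operators, and regard them as operators on $L^2(W_k)$ by restriction and extension by zero. A subsequence converges in the weak operator topology to an operator $T$ of norm at most one. For each $f$, the functions $T^\nu f$ converge locally uniformly, so $Tf$ is holomorphic.

A test function $g$ for (\ref{approx}) on $W_k$ restricts to a test function on $W^\nu$. Hence (\ref{approx}) passes to the limit. By local uniform convergence, $|Tf|_s\leq k\|f\|_{C^k}$ for all $f\in C_0^\infty(W_k)$. This contradicts Proposition \ref{stage} and proves the claim.

The function $\rho_k$ has a negative maximum on $L_k$. So suitable upper bounds on $\epsilon_{k+1},\epsilon_{k+2},\dots$ guarantee that $L_k\subset W_\infty$. Proceeding inductively, each $\epsilon_l$ has to satisfy only finitely many such bounds. In the end $L_k\subset W_\infty\subset W_k$ for every $k\geq1$, so $W_\infty$ is not $k$-regular for any $k$. Since $M$-regularity implies $k$-regularity for $k\geq M$, the proposition follows.
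\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{proof1}

Choose $\beta$ so large that there is an admissible $s$ with
\[
\frac{\pi}{2\beta}<s<\min\Big\{\frac12,\ \frac{\epsilon}{2+\epsilon}\Big\}.
\]
Put $\gamma=a=1$, and choose $N$ so that (\ref{parameters}) holds.

The set $\{\Psi_0\leq1\}$ is a compact subset of $\{|x|<2\}$. Where $\Psi_0$ is positive, its derivative along the dilations $(x,y)\mapsto(\lambda x,\lambda y)$ is positive. Also $\partial\rho_0/\partial w\neq0$ unless $w=e^{i\beta x}$. It follows that $\{\rho_0<0\}$ is a bounded domain and that $d\rho_0\neq0$ on its boundary.

Since $\rho_\infty\geq\rho_0$, the same is true of $\Omega=\{\rho_\infty<0\}$ when the $\epsilon_k$ are small enough. Choose the $\epsilon_k$ by Proposition \ref{limit}, subject to this requirement. The domain $\Omega$ is pseudoconvex by Lemma \ref{levi}. Its boundary contains no analytic disc by Lemma \ref{nodisc}.

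We have $W_\infty=\Omega\cap\{|w|<c\}$. By Lemma \ref{local}, the Bergman projection defines an approximate projection on $W_\infty$. Suppose that $|w|^{-s}Pf\in L^2(\Omega)$ for all $f\in C^\infty(\overline\Omega)$. Then the closed graph theorem gives (\ref{loss}) for some $M$, contrary to Proposition \ref{limit}. So there is an $f\in C^\infty(\overline\Omega)$ with
\begin{equation}\label{diverge}
\int_\Omega|Pf|^2|w|^{-2s}\,dV=\infty .
\end{equation}

The hyperplane $w=0$ does not meet $\Omega$, so the distance $\delta$ to the boundary is at most $|w|$. For $0<s<1/2$ we have Hardy's inequality $\|\delta^{-s}g\|\lesssim\|g\|_{W^s}$; see \cite[Chapter 1, Section 11]{LM72}. Hence $Pf\notin W^s(\Omega)$, and so $Pf\notin W^\epsilon(\Omega)$.

Finally, $|w|^{-2s}\in L^{(2+\epsilon)/\epsilon}(\Omega)$ because $s(2+\epsilon)/\epsilon<1$. If $Pf$ were in $L^{2+\epsilon}(\Omega)$, H\"older's inequality would contradict (\ref{diverge}). This proves Theorem \ref{mainthm}. \qed

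\section{Proof of Theorem \ref{2ndthm}}\label{proof2}

We place a sequence of shrinking copies of the model near a point in a flat part of a convex boundary. Write points of $\C^n$ as $(z',w)$ with $z'=(z_1,\dots,z_{n-1})$. The convex domain is $\{\rho_*<0\}$, where
\[
\rho_*=|w-1|^2-1+\chi(|z'|^2-1)^2,
\]
and $p$ is the origin.

The map $\Pi(z')=(z_1,\,z_1z_2-1,\,z_3,\dots,z_{n-1})$ is a biholomorphism from $\{z_1\neq0\}$ onto $\C^*\times\C^{n-2}$. Let
\[
K=\Pi^{-1}\{|x|\leq2,\ \max_j|y_j|\leq1/2\}.
\]
This compact set is polynomially convex. Indeed, it is defined by the inequalities $|z_1z_2-1|\leq1/2$, $|z_j|\leq1/2$ for $j\geq3$, $|z_1|\leq e^2$ and $|z_2/(z_1z_2)|\leq e^2$. Moreover $1/(z_1z_2)$ is a uniform limit of polynomials on $\{|z_1z_2-1|\leq1/2\}$.

For $i\geq1$ put $p_i=(2^{-i},0,\dots,0)$ and $\delta_i=4^{-i}/100$, and define
\[
K_i=p_i+\delta_iK,\qquad \Pi_i(z')=\Pi\big((z'-p_i)/\delta_i\big),\qquad x_i=x\circ\Pi_i,\qquad X=\{0\}\cup\bigcup_iK_i.
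\]
The projections of the $K_i$ to the $z_1$-plane lie in disjoint closed discs that shrink to $0$. By Mergelyan's theorem, a continuous function that is constant on each of these discs is a uniform limit of polynomials in $z_1$ on their union with $\{0\}$. It follows that $X$ is polynomially convex. So there is a smooth plurisubharmonic function $v\geq0$ on $\C^{n-1}$ that vanishes exactly on $X$ and is strictly plurisubharmonic off $X$; see \cite[Theorem 1.3.8]{St07}.

Choose cutoff functions $0\leq\kappa_i\leq1$ with $\kappa_i=1$ near $K_i$. We take their supports to be disjoint, to shrink to $0$, and to lie in $\{|x_i|<3\}\cap\{|z'|<1\}$. Let $Z_i$ be the complement in $\support\kappa_i$ of the interior of $\{\kappa_i=1\}$. This is a compact set disjoint from $X$.

For each $i$ we use a model with $N=2$, $\beta=\gamma=\beta_i<2/37$ and $a=\alpha_i$. Then (\ref{parameters}) holds. Let $U^{(i)}$ be its function $U_\infty$. Given a small $\epsilon>0$, define
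\begin{gather*}
u=\chi(|z'|^2-1)+\epsilon v+\sum_i\alpha_i\kappa_i\,U^{(i)}\circ\Pi_i,\qquad h=\sum_i\beta_i\kappa_ix_i,\qquad\lambda=\sum_i\beta_i\kappa_ix_i^2,\\
\rho=|w-e^{ih}|^2-1+e^\lambda u^2,
\end{gather*}
where the $i$ in $e^{ih}$ is the imaginary unit. For each index $i$, the parameters are chosen in the following order.
\begin{enumerate}
\item With $U_0$ in place of $U^{(i)}$, choose $\alpha_i$ so small that $u$ is strictly plurisubharmonic on $Z_i$. Then $|w-1|^2+u^2$ is strictly plurisubharmonic over $Z_i$.
\item Choose $\beta_i$ so small that $\rho$ is strictly plurisubharmonic on $Z_i\times\{|w|\leq2\}$.
\item Choose the constant $c=c_i<1/i$ of the model and an admissible $s_i>\pi/(2\beta_i)$. Then choose the numbers $\epsilon_k$ of this model by Proposition \ref{limit}, so small that the two preceding properties persist.
\end{enumerate}
We also require that the $i$th term of each of the three series have $C^i$ norm at most $\epsilon2^{-i}$. Then $\rho$ is smooth, and it converges to $\rho_*$ in $C^\infty$ on compact sets as $\epsilon\to0$. Moreover $\rho\geq\rho_*$ for $|z'|\geq1$. So for small $\epsilon$ the set $\Omega=\{\rho<0\}$ is a smooth bounded domain, as close to $\{\rho_*<0\}$ as we wish, and $p\in\partial\Omega$.

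The function $u$ is plurisubharmonic, and off $X$ it is positive and strictly plurisubharmonic. Over the interior of $\{\kappa_i=1\}$, Lemma \ref{levi} applies in the chart $\Pi_i$. At all other boundary points with $z'\neq0$, the function $\rho$ is strictly plurisubharmonic. By continuity of the Levi form, $\Omega$ is pseudoconvex.

Next, consider an analytic disc in $\partial\Omega$. The same two facts show that it is constant on any open set that projects into the complement of $X$. So it projects into $X$, and hence into $\{0\}$ or into a single $K_i$. Over $0$ the boundary is a circle. Over $K_i$ the function $\rho$ is the function $\rho_\infty$ of the $i$th model, written in the chart $\Pi_i$. Both cases are impossible, the second by Lemma \ref{nodisc}. This proves the first assertion.

Finally, let $\widetilde\Omega$ be a smooth bounded pseudoconvex domain that coincides with $\Omega$ in a neighborhood $V$ of $p$. For large $i$ we have $K_i\times\{|w|\leq c_i\}\subset V$. Put
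\[
\Omega'=\widetilde\Omega\cap\big(K_i\times\{|w|<c_i\}\big).
\]
The chart $\Pi_i$ maps $\Omega'$ onto the set $W_\infty$ of the $i$th model. By (\ref{small}) and the choice of $c_i$, the projection of $\Omega'$ is relatively compact in the interior of $K_i$. So $\Omega'$ is open and closed in $\widetilde\Omega\cap\{|w|<c_i\}$.

By Lemma \ref{local}, the Bergman projection of $\widetilde\Omega$ defines an approximate projection on $W_\infty$. If $\widetilde\Omega$ satisfied condition R, the closed graph theorem would give (\ref{loss}) with $s=s_i$ for some $M$. This contradicts Proposition \ref{limit}, and Theorem \ref{2ndthm} is proved. \qed

\begin{thebibliography}{99}
\bibitem{Ma97} P. Matheos, \emph{A Hartogs domain with no analytic discs in the boundary for which the $\dbar$-Neumann problem is not compact}, Ph.D. thesis, UCLA, 1997.
\end{thebibliography}

\end{document}
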